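# Wave Packets in Slowly Modulated Crystals and Generic Cantor Spectrum in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In one dimension, a generic limit-periodic Schrödinger operator has a Cantor spectrum of measure zero. In higher dimensions this behavior was known for certain separable potentials. We prove that it is generic in dimensions two and three. For a dense $G_\delta$ set of limit-periodic potentials, the spectrum is a Cantor set of Hausdorff dimension zero and is purely singular continuous. In particular, every periodic potential in these dimensions is a uniform limit of periodic potentials with a gap at a prescribed energy. The proof removes the conical band crossings and then confines wave packets by a slow modulation.

**Key words.** Limit-periodic potential, Cantor spectrum, Floquet–Bloch theory, conical points, wave packets, Bethe–Sommerfeld property

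## 1. Introduction and Outline

The spectrum of
$$H_V=-\Delta+V(x),\qquad x\in\mathbb R^d,$$
depends strongly on the dimension. Call $V$ *limit-periodic* if it is a uniform limit of continuous periodic functions. For $d=1$, a generic limit-periodic potential has Cantor spectrum [AS, M], and this spectrum has measure zero [A, DFL]. The reason is that a weak grating opens a gap at any chosen energy. For $d\ge2$, a weak grating acts only on a thin strip of the Fermi surface, and the spectrum of a smooth periodic operator contains a half-line [P].

Our main result, Theorem 5.1, says that the generic behavior in dimensions $2$ and $3$ is nevertheless that of dimension $1$. *For generic limit-periodic $V$, the spectrum of $H_V$ is a Cantor set of Hausdorff dimension zero.*

The starting point is the method of Fefferman and Weinstein [FW] for honeycomb structures. They write a solution as a slowly modulated superposition of Floquet–Bloch states, obtain an equation for the envelope as a non-resonance condition, and estimate the spectrally distant components separately. At a conical point their envelope equation is a Dirac system, which couples two bands however slow the modulation is. We use the method to design a potential, in two stages.

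First we remove the conical points from most of a given energy range. We enlarge the period cell and couple the folded Bloch states through a matrix that forbids multiple eigenvalues. In dimension three the Chern numbers of the Fermi surface obstruct this, so we cancel them beforehand.

Each envelope then obeys a *scalar* equation, to all orders. In the second stage we add a small, slowly varying potential that is a staircase with bounded plateaus. On its steep parts the envelope equation is nearly integrable and does not propagate. Wave packets are therefore trapped, and the bands become narrower than any prescribed inverse power of the period.

Earlier results in several dimensions concern two other classes of potentials.

1. **Potentials whose spectrum contains a half-line.** Karpeshina and Lee [KL] prove this for planar limit-periodic potentials with super-exponentially convergent approximants. Karpeshina, Parnovski and Shterenberg [KPS] prove it for quasi-periodic trigonometric polynomials with generic frequencies.

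2. **Special potentials with Cantor spectrum.** The closest work is that of Damanik, Fillman and Gorodetski [DFG]. They obtain zero-dimensional spectrum for separable limit-periodic potentials $\sum_jW(x_j)$, by adding one-dimensional spectra. Such potentials form a nowhere dense set. For particular quasi-periodic families, see [HLQZ, KaPS].

Several of our tools have known antecedents. Approximating by periodic operators with very thin bands is Avila's strategy [A]. Perturbations of larger period are used to control band edges in [PSh]; see also [TY] for generic band edges. The coupling matrix of Section 3 is suggested by the Maryland model [GFP]. The expansion of Section 4 is a form of the one in [PST]. Section 7 adapts Nekhoroshev's geometry of resonances [N2], whose quantum counterparts appear in [PSo, BL].

### 1.1. Outline of the paper

Section 2 recalls Floquet–Bloch theory and describes generic periodic potentials. Section 3 removes the band crossings. Section 4 derives the envelope equation. Theorem 5.1 is stated in Section 5 and proved in Sections 6 and 7. Appendix A shows that, on a generic background, a potential can imitate any coupling of Bloch states of equal energy.

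### 1.2. Notation

1. Potentials are real, $D=-i\nabla$, and $d\in\{2,3\}$.
2. For a lattice $\Lambda$, the dual lattice is $\Lambda^*$ and $\mathbb T_\Lambda=\mathbb R^d/\Lambda^*$.
3. Inner products are antilinear in the first entry.
4. An operator is *real* if it commutes with complex conjugation.
5. For bounded $S\subset\mathbb R$, $|S|_s$ is the infimum of $\sum|I_j|^s$ over finite covers of $S$ by open intervals.
6. $\mathcal I$ denotes a finite union of compact intervals.

## 2. Periodic Potentials and Their Fermi Surfaces

### 2.1. Floquet–Bloch theory

Let $V$ be continuous and $\Lambda$-periodic. Let $L^2_k(\Lambda)$ be the space of functions with $\psi(x+v)=e^{ik\cdot v}\psi(x)$ for $v\in\Lambda$, with the mean-square norm. The eigenvalues of $H_V$ on it are $\mu_1(k)\le\mu_2(k)\le\cdots$, and the spectrum of $H_V$ is the union of their ranges [RS]. Conjugation gives $\mu_b(-k)=\mu_b(k)$. The min-max principle gives
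$$\Big|\sqrt{\mu_b(k)+\|V\|_\infty}-\sqrt{\mu_b(k')+\|V\|_\infty}\Big|\le|k-k'|.\tag{2.1}$$
The Fermi surface $F_E\subset\mathbb T_\Lambda$ is the set of $k$ at which $E$ is an eigenvalue. Where $E$ is simple, $\mu$ denotes the analytic branch through it.

A finite subgroup $A\subset\mathbb T_\Lambda$ determines a sublattice $\Lambda_A$ with
$$\mathbb T_{\Lambda_A}=\mathbb T_\Lambda/A,\qquad L^2_k(\Lambda_A)=\bigoplus_{q\in A}L^2_{k+q}(\Lambda).$$
Cyclic subgroups can be taken arbitrarily dense: use the generator $(N^{-1},\dots,N^{-d})$ in a basis of $\Lambda^*$.

### 2.2. Generic periodic potentials

A *coupling* for $\Lambda_A$ is a norm-continuous family of compact self-adjoint operators $B(k)$ on $L^2_k(\Lambda_A)$ such that $\overline{B(k)\psi}=B(-k)\overline\psi$.

**Definition 2.1.** A $\Lambda$-periodic $V$ is *flexible* if the following holds for every $A$, every coupling $B$, and all $a,\theta>0$. There is a smooth $\Lambda_A$-periodic potential $W$ such that
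$$|\langle\psi,(W-B(k))\psi'\rangle|<\theta\tag{2.2}$$
for all $k$ and all normalized eigenfunctions $\psi,\psi'\in L^2_k(\Lambda_A)$ of $H_V$ with a common eigenvalue $E\le a$.

**Proposition 2.2.** *The flexible potentials are residual in $C(\mathbb R^d/\Lambda)$.*

The proof is in Appendix A.

**Proposition 2.3.** *For a residual set of flexible $V$, every rational $E$ has these properties:*

- **(G1)** *$F_E$ contains no point of finite order in $\mathbb T_\Lambda$.*
- **(G2)** *$E$ is a simple eigenvalue at each point of $F_E$.*
- **(G3)** *If $k_1,\dots,k_r\in F_E$ are distinct and differ by points of finite order, then $\nabla\mu(k_1),\dots,\nabla\mu(k_r)$ are linearly independent.*

*Proof of Proposition 2.3:* Fix $E$. For fixed $b$ and $k$, the set $\{V:\mu_b(k)=E\}$ is closed and nowhere dense. This gives (G1).

For the rest we use a standard consequence of the Sard–Smale theorem [Sm]. If $f(k,V)\in\mathbb R^r$ is smooth on an open set and $\partial_Vf$ is onto there, then $0$ is a regular value of $f(\cdot,V)$ for $V$ outside a meagre set. By separability, it suffices to apply this locally, near each pair $(k,V)$ with $V$ flexible and $k$ of infinite order. At such a pair $k\neq-k$ in every $\mathbb T_{\Lambda_A}$, so a coupling may be prescribed freely at $k$.

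Suppose $E$ has multiplicity exactly $m\ge2$ at the pair. Nearby, the cluster of $m$ eigenvalues is the spectrum of a smooth Hermitian matrix $\mathcal M(k,V)$. Let $f\in\mathbb R^4$ be the upper left $2\times2$ block of $\mathcal M-E$. Its derivative in the direction $W$ is $(\langle\psi_i,W\psi_j\rangle)_{i,j\le2}$. By flexibility this map has dense range, so it is onto. Since $d<4$, $f(\cdot,V)$ has no zeros for generic $V$. But $f$ vanishes wherever the whole cluster equals $E$. Ranging over all clusters gives (G2).

For (G3), fix distinct $q_1,\dots,q_r$ in a finite group $A$, and take $f=(\mu(k+q_i)-E)_{i\le r}$. Its derivative is $W\mapsto(\langle\psi_i,W\psi_i\rangle)_i$. By flexibility this is onto for $\Lambda_A$-periodic $W$. It is unchanged when $W$ is averaged over $\Lambda/\Lambda_A$, so it is also onto for $\Lambda$-periodic $W$. ∎

## 3. Band Crossings

**Definition 3.1.** $V$ is *simple on $\mathcal I$* if every eigenvalue $\mu_b(k)\in\mathcal I$ is simple. The eigenspaces then form a line bundle $\mathcal L$ over
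$$\mathcal F=\{(k,E):E\in\mathcal I,\ k\in F_E\}.$$
A continuous section $u$ is *real* if $u(-k,E)=\overline{u(k,E)}$. We call $V$ *trivial on $\mathcal I$* if it is simple there and $\mathcal L$ has a real section without zeros.

Any real section extends to a slightly larger set of energies, with compact support in the interior of that set. Summing the extension over the eigenvalues at $k$ gives a continuous family
$$v(k)\in L^2_k(\Lambda),\qquad v(-k)=\overline{v(k)},\tag{3.1}$$
whose projection on $\mathcal L_{(k,E)}$ is $u(k,E)$. For a fixed lattice, simplicity on $\mathcal I$ persists under uniformly small perturbations. So does triviality, since one may project $v(k)$ on the perturbed eigenspaces.

### 3.1. A coupling that forbids degeneracy

**Lemma 3.2.** *Let $C$ be the $m\times m$ matrix with entries $i\operatorname{sgn}(j-l)$. For every real diagonal matrix $\mathcal D$,*
$$\|x\|\le3^m\Big(\|(\mathcal D+C)x\|+\Big|\sum_lx_l\Big|\Big).$$

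*Proof of Lemma 3.2:* Let $r$ be the expression in parentheses. We have
$$((\mathcal D+C)x)_j=(\mathcal D_{jj}+i)x_j+2i\sum_{l<j}x_l-i\sum_lx_l.$$
Hence $|x_j|\le r+2\sum_{l<j}|x_l|$, and induction gives $\sum|x_j|\le3^mr$. ∎

Let $A$ be cyclic of order $n$, with generator $\omega$. Call $(k,E)\in\mathcal F$ a *crossing* if $k+q\in F_E$ for some nonzero $q\in A$. Given $u$ and $v$ as in (3.1), put
$$S_k(\psi)=\sum_{j=0}^{n-1}e^{i\pi j/n}\langle v(k+j\omega),\psi\rangle,\qquad k\in\mathbb T_\Lambda,\quad\psi\in L^2_k(\Lambda_A).$$

**Proposition 3.3.** *Let $V$ be flexible and simple on $\mathcal I$. Let $u$ be a real section with $\|u\|=1$ at all crossings. There is a $\Lambda_A$-periodic potential $W$ such that:*

1. *For small $t>0$, the potential $V+tW$ is simple on $\mathcal I$ with respect to $\Lambda_A$.*
2. *Let $\mathcal N\subset\mathbb T_\Lambda\times\mathcal I$ be an open neighborhood of the zeros of $u$. For small $t>0$, we have $S_k(\psi)\neq0$ whenever $\psi\in L^2_k(\Lambda_A)$ is an eigenfunction of $H_{V+tW}$ with eigenvalue $E\in\mathcal I$, and $(k+A)\times\{E\}$ misses $\mathcal N$.*

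*Proof of Proposition 3.3:* Put $c(0)=0$ and $c(j)=ie^{-i\pi j/n}$ for $0<j<n$, and extend $c$ with period $n$. Then $c(-j)=\overline{c(j)}$, and
$$c(j-l)=e^{-i\pi j/n}\,i\operatorname{sgn}(j-l)\,e^{i\pi l/n},\qquad0\le j,l<n.\tag{3.2}$$
The formula
$$B(k)\psi=\sum_{j,l}c(j-l)\,\langle v(k+l\omega),\psi\rangle\,v(k+j\omega)$$
is invariant under $k\mapsto k+\omega$ and defines a coupling. Choose $W$ by (2.2), with $a\ge\max\mathcal I$ and $\theta=3^{-n}/2$.

Take any sequence $t\to0$ and normalized eigenfunctions $\psi_t$ of $H_{V+tW}$ at $(k_t,E_t)$, with $E_t\in\mathcal I$. Along a subsequence, $(k_t,E_t,\psi_t)\to(k,E,\psi)$, where $\psi$ is a normalized eigenfunction of $H_V$. Let $\mathcal J=\{j:k+j\omega\in F_E\}$.

Suppose $|\mathcal J|\ge2$. For $j\in\mathcal J$, take normalized eigenfunctions $e_{j,t}$ of $H_V$ at $k_t+j\omega$ converging to $u(k+j\omega,E)$. Then
$$\frac{\mu(k_t+j\omega)-E_t}{t}\,\langle e_{j,t},\psi_t\rangle+\langle e_{j,t},W\psi_t\rangle=0.$$
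Put $x_j=e^{i\pi j/n}\langle e_{j,t},\psi_t\rangle$, so that $\|x\|\to1$. By (2.2) and (3.2), $\|(\mathcal D_t+C)x\|\le\theta+o(1)$ for some real diagonal $\mathcal D_t$. Lemma 3.2 now gives $|S_k(\psi)|\ge\theta$.

Suppose $|\mathcal J|=1$. Then $E_t$ is simple for small $t$, and $|S_k(\psi)|=\|u(k+j\omega,E)\|$.

A multiple eigenvalue would have an eigenfunction with $S_{k_t}(\psi_t)=0$. Both assertions therefore follow by contradiction. ∎

### 3.2. Cancellation of the Chern numbers

**Proposition 3.4.** *Let $V_0$ be continuous and periodic, and let $a,s,\varepsilon>0$. There are a periodic $V_1$ and a set $\mathcal I\subset[-a,a]$ such that $V_1$ is trivial on $\mathcal I$ and*
$$\|V_1-V_0\|_\infty<\varepsilon,\qquad\big|[-a,a]\setminus\mathcal I\big|_s<\varepsilon.$$

*Proof of Proposition 3.4:* Choose $V$ near $V_0$ as in Proposition 2.3, and start with $\mathcal I=[-a,a]$. We shall *trim* $\mathcal I$ finitely many times, deleting short intervals around finitely many energies. Each trimming costs as little as we wish in $|\cdot|_s$.

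We use the fact that a compact semianalytic subset of $\mathbb T_\Lambda\times\mathbb R$ has finitely many components. Thus its set of energies is finite whenever that set has empty interior.

*Step 1: smooth Fermi surfaces.* By (G2) we may trim so that $V$ is simple on $\mathcal I$. By Sard's theorem we may then trim the critical values of $\mu$. We also trim the eigenvalues at the points with $2k=0$. Now each $F_E$ is a closed manifold on which $\iota:k\mapsto-k$ acts freely.

The flow of $\nabla\mu/|\nabla\mu|^2$ commutes with $\iota$ and identifies the $F_E$ within each interval of $\mathcal I$. Real sections are the sections of the real plane bundle $\mathcal L/\iota$. If $d=2$, then $F_E/\iota$ is one-dimensional, so this bundle has a section without zeros and we are done. Assume $d=3$ from now on.

Orient $F_E$ by $\nabla\mu$. Then
$$\deg(\mathcal L|_{F_E})=0.\tag{3.3}$$
This is the Nielsen–Ninomiya argument [NN]. The first $b$ eigenfunctions span a bundle $\mathcal V_b$ over $\{\mu_b\le E\le\mu_{b+1}\}$. By Stokes' theorem, $\mathcal V_b$ has the same degree on $\{\mu_b=E\}$ as on $\{\mu_{b+1}=E\}$. On $\{\mu_b=E\}$ we have $\mathcal V_b=\mathcal V_{b-1}\oplus\mathcal L$. The sum over $b$ telescopes to (3.3).

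The map $\iota$ reverses the orientations of both $F_E$ and $\mathcal L$. So a real section has equal indices at $k$ and $-k$, and each component of $F_E/\iota$ carries an integer total index. These integers sum to zero by (3.3). Zeros can be moved within a component, and created or cancelled in opposite pairs. Hence every finite configuration with the correct totals is the zero set of a real section.

*Step 2: making all components cross.* For rational $E$, no component of $F_E$ is flat. Indeed, a flat component is a translate of a subtorus, which violates (G3) with $r=2$. The integral of the squared second fundamental form over a component is analytic in $E$, so we may trim all energies having a flat component.

Any two components $\Sigma,\Sigma'$ of $F_E$ now contain points with non-parallel normals, so $\Sigma'-\Sigma$ contains a ball. By compactness its radius can be taken uniform in $E\in\mathcal I$. Choose a cyclic group $A$ meeting all these balls. Trim again so that (G3) holds for all $E\in\mathcal I$ when the differences lie in $A$. In $\mathbb T_\Lambda/A$, any two components now meet transversally along curves, and there are finitely many triple points.

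*Step 3: placing the zeros.* Fix $E_0\in\mathcal I$. By Step 1, the required indices can be grouped in pairs: $+1$ on a component $\Sigma^+$ and $-1$ on a different component $\Sigma^-$, together with their images under $\iota$.

For each pair, choose a point of $\mathbb T_\Lambda/A$ through which exactly two sheets pass, one from $\Sigma^+$ and one from $\Sigma^-$. Let these points and their negatives all be distinct. Near such a point take coordinates
$$y_1=\mu^+-E_0,\qquad y_2=\mu^--E_0,\qquad y_3,$$
where $\mu^\pm$ are the two branches. Work in a small box $Q=\{\max|y_i|\le3\rho\}$. Let $b^+$ and $b^-$ be the balls of radius $\rho/4$ about $(0,\rho,0)$ and $(\rho,0,0)$.

Choose a real section over $F_{E_0}$ whose only zeros are the centers of the balls $b^\pm$ and their negatives, with indices $\pm1$. Extend it to a short interval of energies within $|E-E_0|\le\rho/10$. The zeros stay well inside the balls, which contain no crossings. Normalize so that $\|u\|=1$ outside the balls.

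Finitely many such intervals cover $\mathcal I$. After trimming, each component of $\mathcal I$ lies in one of them, and we obtain a real section $u$ over all of $\mathcal F$. Let $V_1=V+tW$, with $W$ from Proposition 3.3 and $t$ small. Then $V_1$ is simple on $\mathcal I$. Trim its critical values and its eigenvalues at the points with $2k=0$. Denote its Fermi surfaces and line bundle by $F'_E$ and $\mathcal L'$.

*Step 4: cancellation.* In $Q$, the two eigenvalues of $H_{V_1}$ near $E_0$ are those of a Hermitian matrix
$$E_0+\operatorname{diag}(y_1,y_2)+O_{C^1}(t).$$
The lower eigenvalue increases at rate $1+O(t)$ in the direction $(1,1,0)$. Its $E$-level set is therefore a continuous graph over the rectangle $|y_1-y_2|\le2\rho$, $|y_3|\le\rho$. This connected graph contains both discs $F'_E\cap b^\pm$. Thus the two discs lie in the same component of $F'_E$.

The product $\prod_{q\in A}S_{k+q}$ is a continuous section of $(\mathcal L')^{-n}$ over $F'_E$. By Proposition 3.3 it has no zeros outside the discs. As $t\to0$, each disc converges in $C^1$, with its orientation, to a disc of $F_E$. There the section converges to a nonzero constant times $\langle u,\cdot\rangle^n$. Its total indices on the two discs are therefore $-n$ and $+n$.

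These cancel, so $\mathcal L'$ has degree zero on every component of $F'_E$. By Step 1, $V_1$ is trivial on $\mathcal I$. ∎

## 4. The Effective Lattice Equation

Let $H=H_V$ with $V$ smooth. After a linear change of variables the lattice is $\mathbb Z^d$; we use only that $H$ is real, periodic and elliptic. Let $\mu$ be a band function that is simple for every $k$.

The Berry curvature of the band is odd in $k$, so its Chern numbers vanish. There is thus a smooth normalized eigenfunction $\Phi(x;k)$, periodic in $k$. The Bloch transform
$$w^\sharp(x;k)=\sum_je^{ik\cdot j}w(x-j)$$
identifies Schwartz functions with smooth functions that are periodic in $k$ and $k$-pseudo-periodic in $x$. Define $w_0$ by $w_0^\sharp=\Phi$, and put
$$\mathcal W_0\alpha=\sum_m\alpha(m)\,w_0(\cdot-m).$$

Let $h=1/L$ with $L\in\mathbb N$. We work with functions and sequences that have a fixed quasi-momentum $\kappa$ with respect to $L\mathbb Z^d$. Norms are now integrals or sums over one period, and all estimates are uniform in $\kappa$. The map $\mathcal W_0$ is an isometry onto the subspace of the band $\mu$.

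Consider $L\mathbb Z^d$-periodic potentials $U$ satisfying
$$|\partial^\gamma U|\le C_\gamma h^{|\gamma|/2}\qquad(\gamma\neq0).\tag{4.1}$$
No bound on $U$ itself is assumed. Write $z(m)=(\partial^\gamma U(m))_{\gamma\ne0}$.

**Proposition 4.1.** *Fix $M\in\mathbb N$. There are $w(y;z)$ and $p(j;z)$, polynomial in finitely many $z_\gamma$, Schwartz in $y\in\mathbb R^d$ and $j\in\mathbb Z^d$, and independent of $U$ and $h$, with the following property. The operators*
$$\mathcal W\alpha=\sum_m\alpha(m)\,w(\cdot-m;z(m)),\qquad(P\alpha)(l)=\sum_mp(l-m;z(m))\,\alpha(m),$$
*and $\mathcal P=U+P$ satisfy*
$$(H+U)\mathcal W=\mathcal W\mathcal P+O(h^M),\tag{4.2}$$
$$\mathcal W=\mathcal W_0+O(h^{1/2}),\qquad P=\mu(D)+O(h^{1/2}).\tag{4.3}$$

*Proof of Proposition 4.1:* Give $z_\gamma$ the weight $|\gamma|$. Let $\partial_i$ act on polynomials in $z$ as the derivation $z_\gamma\mapsto z_{\gamma+e_i}$. We seek formal series $w=\sum w_r$ and $p=\sum p_r$, with terms of weight $r$, such that
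$$\Big(H+\sum_{\gamma\ne0}\frac{z_\gamma y^\gamma}{\gamma!}\Big)w(y)=\sum_jp(j)\sum_\gamma\frac{j^\gamma}{\gamma!}(\partial^\gamma w)(y-j).$$
Write $\hat p(k)=\sum_jp(j)e^{-ik\cdot j}$. At weight zero, take the given $w_0$ and $\hat p_0=\mu$. At weight $r\ge1$, the Bloch transform of the equation is
$$(H-\mu(k))\,w_r^\sharp=\hat p_r\Phi+f_r^\sharp,$$
where $f_r$ is a Schwartz function determined by the earlier terms. The non-resonance condition gives $\hat p_r=-\langle\Phi,f_r^\sharp\rangle$. The reduced resolvent, which is smooth in $k$, then gives $w_r$.

Keep the terms of weight less than $2M$. By (4.1) and Taylor's formula, the functions $\Psi_m=w(\cdot-m;z(m))$ satisfy
$$(H+U)\Psi_m=U(m)\Psi_m+\sum_jp(j;z(m))\Psi_{m+j}+O\big(h^M\langle x-m\rangle^{-d-1}\big).$$
Schur's test gives (4.2) and (4.3). ∎

With $G=\mathcal W^*\mathcal W=1+O(h^{1/2})$, the self-adjointness of $H+U$ and (4.2) give
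$$G\mathcal P=\mathcal P^*G+O(h^M).\tag{4.4}$$

## 5. Thin Spectrum; Statement of Main Result, Theorem 5.1

Let $\mathrm{LP}(\mathbb R^d)$ be the set of limit-periodic potentials. It is a complete metric space in the uniform distance.

**Theorem 5.1.** *Let $d=2$ or $3$.*

1. *Let $V$ be continuous and periodic, and let $a,s,\varepsilon>0$. There is a smooth potential $V'$, periodic with respect to a sublattice of the periods of $V$, such that*
$$\|V'-V\|_\infty<\varepsilon,\qquad\big|\operatorname{spec}(H_{V'})\cap[-a,a]\big|_s<\varepsilon.$$
2. *For a dense $G_\delta$ set of $V\in\mathrm{LP}(\mathbb R^d)$, the spectrum of $H_V$ has Hausdorff dimension zero, has no isolated points, and is purely singular continuous.*

**Remark 5.2.** Take $s=1$ in part 1 and add a small constant to $V'$. This opens a gap at any prescribed energy.

**Remark 5.3.** We obtain no bound on the period of $V'$, and we do not treat $d\ge4$. In those dimensions a generic Fermi surface may contain multiple eigenvalues, so Section 3 does not apply.

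## 6. Proof of Theorem 5.1

The theorem reduces to the following statement about simple narrow bands.

**Proposition 6.1.** *There is an integer $J=J(d)$ with the following property. Let $V$ be smooth and periodic, and let $\delta>0$. Suppose that every band function whose range meets $\mathcal I+[-2\delta,2\delta]$ is everywhere simple and has oscillation at most $\delta/(2J)$. Fix $R\in\mathbb N$.*

*For all small $h=1/L$ there is a smooth potential $U$, with $0\le U\le\delta$ and periods $L$ times those of $V$, such that $\operatorname{spec}(H_{V+U})\cap\mathcal I$ lies within $h^R$ of a set of at most $Ch^{-d}$ numbers. The constant $C$ does not depend on $h$.*

*Proof of part 1:* Proposition 3.4, applied with $\varepsilon/4$, gives $V_1$ and $\mathcal I_1$. By Proposition 2.2 we may assume that $V_1$ is flexible with respect to the lattice for which it is trivial. Choose $\delta<\varepsilon/4$ so small that
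$$\mathcal I=\{E:[E-3\delta,E+3\delta]\subset\mathcal I_1\}$$
satisfies $|[-a,a]\setminus\mathcal I|_s<\varepsilon/2$.

By (2.1), a sufficiently dense cyclic group $A$ has this property: for every $\Lambda_A$-periodic potential bounded by $\|V\|_\infty+\varepsilon$, each band meeting $[-a,a]$ has width at most $\delta/(2J)$.

Apply Proposition 3.3 with this $A$ and a real section of unit length, and then mollify. We obtain a smooth $V_2$, simple on $\mathcal I_1$, with $\|V_2-V\|_\infty<\varepsilon/2$. Any band of $V_2$ meeting $\mathcal I+[-2\delta,2\delta]$ lies in $\mathcal I_1$, so Proposition 6.1 applies. For $V'=V_2+U$ and $Rs>d$,
$$\big|\operatorname{spec}(H_{V'})\cap[-a,a]\big|_s<\frac\varepsilon2+Ch^{-d}(3h^R)^s<\varepsilon$$
when $h$ is small. ∎

*Proof of part 2:* The set of $V$ with $|\operatorname{spec}(H_V)\cap[-n,n]|_{1/n}<1/n$ is open, and it is dense by part 1. On the intersection over $n$, the spectrum has Hausdorff dimension zero. In particular there is no absolutely continuous spectrum.

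Simon [Si] proved that the operators without eigenvalues form a $G_\delta$ in any complete metric space of self-adjoint operators in which convergence implies strong resolvent convergence. In our case this set contains all periodic potentials, by Thomas's theorem [RS], so it is dense. Finally, an isolated point of the spectrum would be an eigenvalue. ∎

## 7. Proof of Proposition 6.1

We use the coordinates of Section 4, and write $X=hx\in\mathbb R^d/\mathbb Z^d$.

### 7.1. The modulating potential

A function $\varphi$ is *steep* on a set $\mathcal O$ if $|\nabla\varphi|$ is bounded below there and there are $c,\xi_0>0$ and $\ell\ge1$ such that
$$\max_{0\le r\le\xi}\ \min_{y\in\Pi,\ |y|=r}|\pi_\Pi\nabla\varphi(X+y)|\ge c\,\xi^\ell\tag{7.1}$$
for all $X\in\mathcal O$, $\xi\le\xi_0$, and nonzero subspaces $\Pi\perp\nabla\varphi(X)$. Here $\pi_\Pi$ is the orthogonal projection.

We use the following theorem of Nekhoroshev [N1, N2]. There are closed semialgebraic sets of $r$-jets, with codimension tending to infinity with $r$, such that a smooth function is steep near every noncritical point at which its jet lies outside the set. By jet transversality, a generic smooth function on the torus is therefore steep near its zero set.

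Take a finite partition of unity $\{\chi_i\}$ on the torus, each $\chi_i$ supported in a closed ball of radius $1/8$. List the functions
$$1,\quad1-2\chi_1,\quad1-2\chi_1-2\chi_2,\quad\dots,\quad-1,$$
repeating each ten times. Add to all of them the same small generic function. The result is a sequence $\varphi_1\ge\dots\ge\varphi_J$ such that:

- the first ten are positive and the last ten are negative;
- any nine consecutive ones agree outside a single ball of radius $1/8$;
- each $\varphi_j$ is steep on $\{|\varphi_j|\le2\eta_0\}$, for some $\eta_0>0$.

Let $\tau$ be smooth and nondecreasing, with $\tau=0$ on $(-\infty,-1]$, $\tau(-t)=1-\tau(t)$, and $\sum_{j\in\mathbb Z}\tau'(t-j)=1$. Then $\sum_{j\ge1}\tau(t-j)=t-\frac12$ for $t\ge1$. With $\delta'=\delta/J$, define
$$g(x)=\sum_{j=1}^J\tau\big(h^{-1/2}\varphi_j(hx)-j\big),\qquad U=\delta'g.$$
Then (4.1) holds, and $10\le g\le J-10$ for small $h$.

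**Lemma 7.1.** *For each $c\in(8,J-8)$ there are $\varphi\in\{\varphi_j\}$ and one of the above balls $b$ such that, wherever $hx\notin b$ and $|g(x)-c|<2$,*
$$U(x)=\widetilde U(x):=\delta'\big(h^{-1/2}\varphi(hx)-\tfrac12\big).\tag{7.2}$$

*Proof of Lemma 7.1:* Let $i$ be an integer nearest to $c$, and put $\varphi=\varphi_i$. Choose $b$ so that $\varphi_{i-4}=\dots=\varphi_{i+4}$ outside $b$. Put $t=h^{-1/2}\varphi(hx)$.

By monotonicity, $t>i+4$ implies $g\ge i+\frac72$, and $t<i-4$ implies $g\le i-\frac92$. So $|t-i|\le4$. The terms of $g$ with $j\le i-5$ then equal $1$, and those with $j\ge i+5$ vanish. The same is true of $\tau(t-j)$. Hence $g=\sum_{j\ge1}\tau(t-j)=t-\frac12$. ∎

Thus, near a given level and outside a ball, the small potential $U$ agrees with a potential of amplitude $h^{-1/2}$.

### 7.2. A normal form

Put $M=2R+1$. Fix a band and a function $\varphi$. The potential $\widetilde U$ also satisfies (4.1). Let $\widetilde{\mathcal P}=\widetilde U+\widetilde P$ and $\widetilde G$ be the corresponding operators of Section 4.

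Call an operator *pseudolocal* if it is $O(h^\infty)$ between any two fixed disjoint closed subsets of the $X$-torus. Fix $\nu>0$, to be chosen in Lemma 7.3. Join $m$ and $m+j$ in $\mathbb Z^d$ by an edge if
$$|j|\le h^{-\nu},\qquad|\widetilde U(m+j)-\widetilde U(m)|\le2h^{5/8}.\tag{7.3}$$
Call the components of this graph *clusters*.

**Lemma 7.2.** *There are uniformly bounded pseudolocal operators $T,T'$ and a periodic Hermitian matrix $N$, block diagonal with respect to the clusters, such that*
$$T\widetilde{\mathcal P}^*=NT+O(h^M),\qquad T'T=1+O(h^M).$$
*The matrix $N$ does not depend on $\kappa$.*

*Proof of Lemma 7.2:* Let $\mathcal C^a$ be the class of $L\mathbb Z^d$-periodic matrices with entries $K(m+j,m)=k(j;m)$, where $k(j;\cdot)$ is smooth on $\mathbb R^d$ and
$$|\partial_x^\gamma k(j;x)|\le C_{\gamma,r}\,h^{a+7|\gamma|/8}\langle j\rangle^{-r}\quad\text{for all }\gamma,r.$$
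Such a matrix has norm $O(h^a)$. The symbol of a product is $\sum_lk_1(j-l;x+l)k_2(l;x)$. The symbols are scalar, so the mean value theorem gives
$$\mathcal C^a\mathcal C^{a'}\subset\mathcal C^{a+a'},\qquad[\mathcal C^a,\mathcal C^{a'}]\subset\mathcal C^{a+a'+7/8}.\tag{7.4}$$
Commuting with $\widetilde U$ multiplies the symbol by
$$\Omega(j;x)=\widetilde U(x+j)-\widetilde U(x),\qquad|\partial_x^\gamma\Omega|\le C_\gamma|j|\,h^{1/2+|\gamma|}.$$

We have $\widetilde P\in\mathcal C^0$ and $\widetilde G-1\in\mathcal C^{1/2}$. Let $Q$ and $Q'$ be Taylor polynomials in $\widetilde G-1$ approximating $\widetilde G^{1/2}$ and $\widetilde G^{-1/2}$ within $O(h^{M+1})$. By (4.4), $Q'\widetilde{\mathcal P}^*Q$ is Hermitian up to $O(h^M)$. Hence
$$Q'\widetilde{\mathcal P}^*Q=\widetilde U+P_0+O(h^M),$$
where $P_0\in\mathcal C^0$ is the Hermitian part of $Q'[\widetilde U,Q]+Q'\widetilde P^*Q$.

Suppose we have reached $\widetilde U+Z+P_a$. Here $Z\in\mathcal C^0$ is supported in $|\Omega|\le2h^{5/8}$, $P_a\in\mathcal C^a$ with $a\ge0$, and both are Hermitian. Let $\chi$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define, entry by entry,
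$$Z_a=\chi(h^{-5/8}\Omega)\,P_a,\qquad K=\frac{1-\chi(h^{-5/8}\Omega)}{\Omega}\,P_a.$$
Then $Z_a\in\mathcal C^a$ is Hermitian, $K\in\mathcal C^{a-5/8}$ is anti-Hermitian, and $[K,\widetilde U]=Z_a-P_a$. By (7.4), each further commutator with $K$ raises the class by at least $a+\frac14$. Taylor's formula and the unitarity of $e^{K}$ give
$$e^K(\widetilde U+Z+P_a)e^{-K}=\widetilde U+(Z+Z_a)+P_{a+1/4}+O(h^M).$$

After $4M$ steps the remainder is $O(h^M)$. Discarding the entries with $|j|>h^{-\nu}$ costs $O(h^\infty)$ and leaves the matrix $N$. If $Y$ is the product of the unitaries, take $T=YQ'$ and $T'=QY^*$.

It remains to check pseudolocality. Let $f$ be smooth on the $X$-torus. The $r$-fold commutator of $f(h\cdot)$ with $K$ is $O(h^{r-5/8})$. By Duhamel's formula, the $r$-fold commutator with $e^K$ is $O(h^{3r/8})$. Now take $f=1$ on one closed set and $f=0$ on the other. The operators $Q,Q'$ are pseudolocal because their entries decay rapidly. ∎

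**Lemma 7.3.** *If $\nu$ is small enough, the clusters meeting $\{|\varphi|\le\eta_0\}$ have diameter $o(1)$ in the variable $X$, uniformly as $h\to0$.*

*Proof of Lemma 7.3:* Each edge $j$ at $m$ satisfies $|\nabla\varphi(hm)\cdot j|\le Ch^{1/8}$, by (7.3). Put
$$\sigma_0=\tfrac18,\qquad\sigma_i=\frac{\sigma_{i-1}}{3\ell},\qquad\nu=\frac{\sigma_d}{4d}.$$
We show by induction on $i$ that a path in $\{|\varphi|\le2\eta_0\}$, whose steps span a space of dimension at most $i$, has $X$-diameter at most $h^{\sigma_i}$. The case $i=0$ is trivial.

Let the steps span $\Pi$, with $\dim\Pi=i$. We may assume that the diameter exceeds $2h^{\sigma_{i-1}}$. From any vertex $X$, follow the path forward or backward until it first leaves the ball of radius $h^{\sigma_{i-1}}$ about $X$. By induction, the steps of this subpath span $\Pi$. So $\Pi$ has a basis of integer vectors $j$ with
$$|j|\le h^{-\nu},\qquad|\nabla\varphi(X)\cdot j|\le Ch^{\sigma_{i-1}-\nu}.$$
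The Gram determinant of this basis is at least $1$. Therefore, at every vertex,
$$|\pi_\Pi\nabla\varphi(X)|\le Ch^{\sigma_{i-1}-i\nu}\le\eta:=h^{\sigma_{i-1}/2}.$$
For $i=d$ this contradicts the lower bound on $|\nabla\varphi|$.

For $i<d$, fix a vertex $X_0$ and choose $\Pi'\perp\nabla\varphi(X_0)$ with $\|\pi_{\Pi'}-\pi_\Pi\|\le C\eta$. Suppose the path reaches distance $\xi\le\xi_0$ from $X_0$. For each $r\le\xi$ there is then $y\in\Pi'$, with $|y|=r$, such that $X_0+y$ is within $C\eta$ of a vertex. By (7.1), $c\,\xi^\ell\le C\eta$. The diameter is thus at most $C\eta^{1/\ell}\le h^{\sigma_i}$.

In particular, a path starting in $\{|\varphi|\le\eta_0\}$ cannot leave $\{|\varphi|\le2\eta_0\}$. ∎

Let $\mathcal E_h$ consist of two kinds of numbers:

- the eigenvalues of the blocks of $N$ on these clusters, for all relevant bands and all $\varphi_j$;
- the eigenvalues of $H+U$ with $\kappa=0$ that do not exceed $\max\mathcal I+1$.

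By periodicity and comparison with the free operator, $\mathcal E_h$ has at most $Ch^{-d}$ elements.

Suppose, for a contradiction, that
$$(H+U)\psi=E\psi,\qquad\|\psi\|=1,\qquad E\in\mathcal I,\qquad\operatorname{dist}(E,\mathcal E_h)>h^R,$$
for some quasi-momentum $\kappa$. Since $\|(H-E)\psi\|\le\delta$, at least three quarters of the mass of $\psi$ lies in the bands of $H$ meeting $[E-2\delta,E+2\delta]$. For one of these bands, (4.2) and (4.3) show that the envelope $\beta=\mathcal W^*\psi$ satisfies
$$C^{-1}\le\|\beta\|\le C,\qquad(\mathcal P^*-E)\beta=O(h^M).\tag{7.5}$$
Let $\bar\mu$ be the mean of this band function, and put $c=(E-\bar\mu)/\delta'$.

### 7.3. Estimation of $\beta$ away from the energy shell

Where $|g-c|\ge\frac34$, we have $|U+\bar\mu-E|\ge\frac34\delta'$. On the other hand, $\|P^*-\bar\mu\|\le\frac12\delta'+O(h^{1/2})$.

Let $\chi_1$ and $\chi_2$ be smooth cutoff functions of $g-c$, supported in this region, with $\chi_2=1$ near the support of $\chi_1$. Their Lipschitz constants in $x$ are $O(h^{1/2})$. Hence
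$$\|\chi_1\beta\|\le C\|(\mathcal P^*-E)\chi_1\beta\|\le C\|[P^*,\chi_1]\beta\|+Ch^M\le Ch^{1/2}\|\chi_2\beta\|+Ch^M.$$
Iterating $2M$ times with nested cutoffs gives
$$\beta':=\mathbf 1_{\{|g-c|\le1\}}\,\beta=\beta+O(h^M).$$
So $\beta'$ also satisfies (7.5). In particular $9\le c\le J-9$.

### 7.4. Estimation of $\beta$ on the energy shell

Take $\varphi$ and $b$ from Lemma 7.1. Let $b_1,b_2,b_3$ be the balls concentric with $b$, of radii $\frac17,\frac16,\frac15$.

Row $m$ of $\mathcal P^*$ depends only on the jet of $U$ at $m$. Let $hm\notin b$. If $|g(m)-c|<2$, then this row equals that of $\widetilde{\mathcal P}^*$, by (7.2). Otherwise $m$ is at distance at least $C^{-1}h^{-1/2}$ from the support of $\beta'$, and both rows give $O(h^\infty)$ when applied to $\beta'$. Therefore $(\widetilde{\mathcal P}^*-E)\beta'$ is $O(h^M)$ outside $b$. Its total norm is $O(h^{-1/2})$.

Put $\zeta=T\beta'$. By Lemma 7.2,
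$$(N-E)\zeta=O(h^M)\quad\text{outside }b_1.$$
By (7.2), $\beta'$ is supported in $b\cup\{|\varphi|\le Ch^{1/2}\}$. So $\zeta=O(h^\infty)$ outside $b_1\cup\{|\varphi|\le\eta_0\}$.

By Lemma 7.3, a cluster meeting $\{|\varphi|\le\eta_0\}\setminus b_2$ is disjoint from $b_1$ and does not wrap around the torus. On such clusters, $N-E$ has an inverse of norm at most $h^{-R}$. Thus $\zeta=O(h^{M-R})$ outside $b_2$. Applying $T'$, we conclude that
$$\beta=O(h^{R+1})\quad\text{outside }b_3.\tag{7.6}$$

### 7.5. Conclusion of the proof

Restrict $\beta$ to one copy of $b_3$, and extend it periodically to a sequence $\beta_0$ with $\kappa=0$. Different copies are at least $3L/5$ apart. So (7.5) and (7.6) give
$$\|\beta_0\|\ge C^{-1},\qquad(\mathcal P^*-E)\beta_0=O(h^{R+1}).$$
The periodic function $\psi_0=\mathcal WG^{-1}\beta_0$ has norm bounded below. By (4.2) and (4.4),
$$(H+U-E)\psi_0=\mathcal WG^{-1}(\mathcal P^*-E)\beta_0+O(h^M)=O(h^{R+1}).$$
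Hence $E$ is within $Ch^{R+1}$ of an eigenvalue with $\kappa=0$. For small $h$ this contradicts $\operatorname{dist}(E,\mathcal E_h)>h^R$. Proposition 6.1 is proved. ∎

## Appendix A. Couplings Produced by a Potential

*Proof of Proposition 2.2:* Fix $A,B,a,\theta$. If potentials converge uniformly, their pairs $(\psi,\psi')$ in Definition 2.1 converge, along subsequences, to pairs for the limit. So the set of $V$ for which some $W$ satisfies (2.2) is open. The couplings form a separable space, so it suffices to show that this set is dense. We approximate a given trigonometric polynomial $V_0$, and write $H_0=H_{V_0}$.

*Step 1: reduction to a differential operator.* Cutting off high frequencies approximates $B$ uniformly by a finite sum $\sum_qe^{iq\cdot x}g_q(D)$, with $q\in\Lambda_A^*$ and $g_q\in C_c(\mathbb R^d)$.

Polynomials approximate each $g_q$ uniformly with the weight $e^{-|\xi|}$. This follows by duality, since a measure with an exponential moment vanishes if all its moments do. Moreover $\|e^{|D|}\psi\|\le C$ for normalized eigenfunctions of $H_0$ with $E\le a$, because $V_0$ is a trigonometric polynomial.

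Hence there is a differential operator $\mathcal T$, with $\Lambda_A$-periodic trigonometric polynomial coefficients, such that
$$|\langle\psi,(\mathcal T-B)\psi'\rangle|<\theta/2\tag{A.1}$$
for all pairs belonging to $V_0$. Averaging with the adjoint and the complex conjugate, we may take $\mathcal T$ real and symmetric. Let $m$ be its order.

*Step 2: a spanning family.* For $p\in\Lambda^*\setminus\{0\}$, define differential operators $R_j(p)$ by
$$R_{-1}=0,\qquad R_0=|p|^{-2},\qquad|p|^2R_j=-2(p\cdot D)R_{j-1}-[H_0,R_{j-2}].$$
The operator $R_j(p)$ has order $j$ and is homogeneous of degree $-j-2$ in $p$. Its complex conjugate is $R_j(-p)$. For a real trigonometric polynomial $f$, put
$$\mathcal T_j(p,f)=fS+S^*f,\qquad S=R_j(p)+R_j(-p).$$
This operator is real and symmetric. For even $j$ its principal symbol is $4f(x)(2p\cdot\xi)^j|p|^{-2j-2}$.

A real symmetric differential operator has even order, and the powers $(p\cdot\xi)^j$ span the homogeneous polynomials of degree $j$. Descending induction on the order gives
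$$\mathcal T=\sum_{p\in\mathcal Q_0}\sum_{j\le m}\mathcal T_j(p,f_{p,j}),\tag{A.2}$$
where $\mathcal Q_0\subset\Lambda^*$ is a finite set of pairwise non-parallel vectors.

*Step 3: eliminating the distant components.* Let $\mathcal Q=\{lp:p\in\mathcal Q_0,\ 1\le l\le m+1\}$. For a large integer $n$, put $\epsilon=n^{-m-3}$ and
$$Y=\sum_{p\in\mathcal Q}2\cos(np\cdot x),\qquad V_n=V_0+\epsilon Y,\qquad W=\sum_{p\in\mathcal Q}2f_p(x)\cos(np\cdot x).$$
The $f_p$ will be chosen below, bounded with all derivatives uniformly in $n$.

Let $(\psi,\psi')$ be a pair for $V_n$, with eigenvalue $E\le a$. Let $\Pi$ be the spectral projection of $H_0$ on $(-\infty,a+1]$, and put $\mathcal G=(H_0-E)^{-1}(1-\Pi)$, so that $\|\mathcal G\|\le1$. The near components $\phi=\Pi\psi$ and $\phi'=\Pi\psi'$ are bounded in every Sobolev norm. They satisfy
$$\psi=\phi-\epsilon\,\mathcal GY\phi+O_{L^2}(\epsilon^2),\qquad(H_0-E)\phi=O(\epsilon),$$
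the second estimate holding in every Sobolev norm, and likewise for $\phi'$.

Apply $H_0-E$ to $e^{inp\cdot x}\sum_{j\le m+2}n^{-j-2}R_j(p)\phi$. By the recursion, the result is $e^{inp\cdot x}\phi+O(n^{-m-3})$. The projection $\Pi$ is $O(n^{-\infty})$ on such rapidly oscillating functions. Hence
$$\mathcal G\,e^{inp\cdot x}\phi=e^{inp\cdot x}\sum_{j\le m}n^{-j-2}R_j(p)\phi+O(n^{-m-3}).$$
Insert these expansions in $\langle\psi,W\psi'\rangle$. Every term with a remaining rapid phase is $O(n^{-\infty})$, so
$$-\epsilon^{-1}\langle\psi,W\psi'\rangle=\sum_{p\in\mathcal Q}\sum_{i\le m}n^{-i-2}\langle\phi,\mathcal T_i(p,f_p)\phi'\rangle+O(n^{-m-3}).\tag{A.3}$$

Solve the Vandermonde system $\sum_{l=1}^{m+1}c_{jl}\,l^{-i-2}=\delta_{ij}$ for $0\le i,j\le m$, and choose
$$f_{lp}=\sum_{j\le m}n^{j-m}c_{jl}\,f_{p,j},\qquad p\in\mathcal Q_0.$$
By homogeneity and (A.2), the double sum in (A.3) equals $n^{-m-2}\langle\phi,\mathcal T\phi'\rangle$. Thus the potential $W_n=-n^{m+2}\epsilon^{-1}W$ satisfies
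$$\langle\psi,W_n\psi'\rangle=\langle\phi,\mathcal T\phi'\rangle+O(1/n).$$
As $n\to\infty$, any sequence of pairs $(\phi,\phi')$ has a subsequence converging in every Sobolev norm to a pair for $V_0$. By (A.1), $V_n$ and $W_n$ satisfy (2.2) for large $n$. Since $V_n\to V_0$ uniformly, density follows. ∎
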